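\documentclass[a4paper, 11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Commutators and spectral preservers]{Commutators and spectral preservers of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a unital linear map from a Banach algebra $A$ onto a semisimple Banach algebra $B$, and assume that $A$ or $B$ is a $C^*$-algebra. We first show that if $A$ is semisimple and $T$ preserves the spectral radius, then $T$ is a Jordan isomorphism. This proves the Mathieu--Schick conjecture. We then show that if $T$ preserves invertibility, then it is a Jordan homomorphism. Kaplansky's problem thus has a positive solution as soon as one of the two algebras is a $C^*$-algebra; in particular, the Harris--Kadison conjecture is true. We also prove that if $A$ is a $C^*$-algebra spanned by its commutators, then spectral boundedness of $T$ already forces it to be a Jordan homomorphism.
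\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be complex unital Banach algebras, and write $\sigma(x)$ and $r(x)$ for the spectrum and the spectral radius of an element $x$. A linear map $T:A\to B$ is a {\em Jordan homomorphism} if
$$T(x^2)=(Tx)^2\quad\mbox{for all $x\in A$.}$$
We say that $T$ is {\em unital} if $T1=1$, that it {\em preserves invertibility} if $Tx$ is invertible whenever $x$ is, and that it is a {\em spectral isometry} if $r(Tx)=r(x)$ for all $x$. It is {\em spectrally bounded} if $r(Tx)\le c\,r(x)$ for some constant $c$ and all $x$. Unital Jordan homomorphisms preserve invertibility, so Jordan isomorphisms are spectral isometries. This paper is about the converses of these two facts.

Section \ref{s2} deals with the spectral radius. Kadison \cite{Kad} proved that a unital surjective isometry between $C^*$-algebras is a Jordan isomorphism, and Mathieu and Schick \cite{MS1} conjectured that the same holds for spectral isometries. This is known for commutative algebras \cite{N}, for $B(H)$ \cite{BS}, for properly infinite von Neumann algebras \cite{MS2}, for $C^*$-algebras of real rank zero without tracial states \cite{LM}, and for some further classes \cite{MSo}. Our first main result (Theorem \ref{tiso}) proves the conjecture, and even allows one of the two algebras to be an arbitrary semisimple Banach algebra. We also determine the $C^*$-algebras $A\ne\CC$ for which every unital spectrally bounded map onto a semisimple Banach algebra is a Jordan homomorphism. They are precisely those with $A=[A,A]$ (Theorem \ref{tbdd}). This removes the hypothesis of real rank zero from \cite{LM}.

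Section \ref{s3} treats the problem raised by Kaplansky \cite{Kap} in 1970. In its now standard form, it asks whether a unital surjective invertibility preserving map onto a semisimple Banach algebra is a Jordan homomorphism. That the answer is positive when both algebras are $C^*$-algebras is known as the Harris--Kadison conjecture \cite{HK}. Positive answers have been obtained when $B$ is commutative \cite{G,KZ} or has a separating family of finite-dimensional irreducible representations \cite{A1}, for bijections between full operator algebras on Banach spaces \cite{So}, for positive maps between $C^*$-algebras \cite{CHNRR}, when $A$ is a von Neumann algebra or a $C^*$-algebra of real rank zero \cite{A3,CH}, and when $B$ is a $C^*$-algebra with a faithful tracial state \cite{MSz}. The last two are the closest results known to us. They depend on the presence of many projections and of a trace, respectively.

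Our second main result (Theorem \ref{tinv}) needs neither. It states that Kaplansky's problem has a positive solution if $A$ is any $C^*$-algebra, and also if $B$ is any $C^*$-algebra. The case where neither algebra is a $C^*$-algebra is not settled here; we comment on it in the last subsection.

The method comes from Bre\v sar's work \cite{B} on a different subject, the images of noncommutative polynomials. Such an image has no visible algebraic structure, but it is invariant under conjugation. Bre\v sar converts this invariance into information about commutators, either by conjugating with $1\pm\frac u2$ where $u^2=0$ \cite[Lemma 3.10]{B}, or by conjugating with $e^{\lambda x}$ and differentiating \cite[Subsection 3.4]{B}. Commutator identities and square-zero elements then do the rest. We apply this scheme to the set $\Omega$ of elements whose spectrum lies in the open right half-plane. A spectral isometry equips a $C^*$-algebra with a second product, and $\Omega$ is invariant under conjugation with respect to this product too. By differentiating, we find that commutators for the second product act as derivations of the first one. This is the content of Lemma \ref{lkey}, which is the principal new step. It replaces the missing projections by those of the second dual. The use of the open mapping theorem to transfer spectral perturbation estimates is borrowed from Aupetit \cite{A3}, and the use of square-zero elements in the study of spectrally bounded maps from \v Semrl \cite{Se} and Mathieu and Schick \cite{MS2}.

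\section{On the relation between the spectral radius and the Jordan product}\label{s2}

There are four subsections. The first two prepare the tools, which will also serve in Section \ref{s3}, and the other two contain the theorems.

\subsection{Preliminaries}
Unless stated otherwise, Banach algebras are complex and unital, with $\|1\|=1$. We write $K(x)$ for the convex hull of $\sigma(x)$, and set
$$\Omega(A)=\{x\in A\,|\,{\rm Re}\,\lambda>0\mbox{ for every }\lambda\in\sigma(x)\}.$$
This set is open, invariant under conjugation, and consists of invertible elements. A compact convex subset of $\CC$ is the intersection of the closed discs containing it. Hence $K(x)$ is determined by the function $\mu\mapsto r(x-\mu)$. In particular, a unital spectral isometry $T$ satisfies
\begin{equation}\label{ehull}
K(Tx)=K(x)\quad\mbox{for all $x$.}
\end{equation}

A $C^*$-algebra $C$ will be regarded as acting on the Hilbert space $H$ of its universal representation. Thus every state of $C$ is a vector state, and the weak closure of $C$ is the second dual $C^{**}$. We need the following three classical results.
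\begin{enumerate}
\item[(F1)] If $f$ is an entire function with values in a Banach algebra, then $\log r(f(\lambda))$ is subharmonic or identically $-\infty$ (Vesentini; see \cite[Theorem 3.4.7]{A2}).
\item[(F2)] A spectrally bounded linear map from a Banach algebra onto a semisimple Banach algebra is continuous \cite[Theorem 5.5.2]{A2}, and hence open.
\item[(F3)] A continuous linear map $D$ on a semisimple Banach algebra satisfying $D(x^2)=D(x)x+xD(x)$ for all $x$ is a derivation \cite{Si2}.
\end{enumerate}

The next two lemmas are standard.

\begin{lemma}\label{lsub}
Let $B$ be a Banach algebra.
\begin{enumerate}
\item[{\rm (a)}] If $f:\CC\to B$ is entire and $r(f(\lambda))$ is bounded, then $r(f(\lambda))$ and $K(f(\lambda))$ do not depend on $\lambda$.
\item[{\rm (b)}] Let $b\in B$ and let $U\subseteq B$ be a nonempty open set. If $y+\lambda b$ is invertible for all $y\in U$ and $\lambda\in\CC$, then $b$ lies in the radical of $B$.
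\end{enumerate}
\end{lemma}

\begin{proof}
(a) A subharmonic function on $\CC$ that is bounded above is constant. By (F1), $r(f(\lambda)-\mu)$ is therefore independent of $\lambda$ for every $\mu\in\CC$.

(b) The hypothesis says that each $y\in U$ is invertible and $r(y^{-1}b)=0$. Thus $r(zb)=0$ for all $z$ in the open set $U^{-1}$. Fix $z_0\in U^{-1}$ and take any $z\in B$. The function $\log r\big((z_0+\lambda(z-z_0))b\big)$ equals $-\infty$ on a disc, and hence everywhere by (F1). So $r(zb)=0$ for all $z\in B$, which means that $b$ is in the radical.
\end{proof}

\begin{lemma}\label{lop}
\begin{enumerate}
\item[{\rm (a)}] Let $C$ be a $C^*$-algebra, $z\in C$, and $\rho>0$. If $z+y$ is invertible for every $y\in C$ with $\|y\|<\rho$, then $\|z\eta\|\ge\rho\|\eta\|$ for all $\eta\in H$.
\item[{\rm (b)}] Let $x$ be a bounded operator on a Hilbert space and let $c>0$. If $\|(1+\mu x)\xi\|\ge c\|\xi\|$ for all vectors $\xi$ and all $\mu\in\CC$, then $x=0$.
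\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $z=u|z|$ with $u\in C$ unitary, and let $s=\min\sigma(|z|)$. As $z-su$ is not invertible, $s\ge\rho$.

(b) The operator $x$ has no nonzero approximate eigenvalue, so $r(x)=0$. The function $\mu\mapsto(1+\mu x)^{-1}$ is then entire and bounded by $1/c$. By Liouville's Theorem, it is constant.
\end{proof}

\subsection{Two lemmas on derivations}
Both main theorems rest on the following lemma. It applies, in particular, whenever $\Omega(C)$ is invariant under the group $e^{\zeta L}$.

\begin{lemma}\label{lkey}
Let $C$ be a $C^*$-algebra and let $L:C\to C$ be a bounded linear map. Suppose that $e^{\zeta L}(x)$ is invertible for all $x\in\Omega(C)$ and $\zeta\in\CC$. Then $x\mapsto L(x)-xL(1)$ is a derivation of $C$.
\end{lemma}

\begin{proof}
Set $\kappa=e^{\|L\|}$. Take $a\in C$ with $0\le a\le 1$, and let $0<t\le 1$ and $|\zeta|\le 1$. Every element of the open ball with center $a+t$ and radius $t$ has positive invertible real part, so this ball lies in $\Omega(C)$. Its image under $e^{\zeta L}$ therefore consists of invertible elements. Since $\|e^{-\zeta L}\|\le\kappa$, this image contains the open ball with center $e^{\zeta L}(a+t)$ and radius $t/\kappa$. By Lemma \ref{lop}\,(a),
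$$\|e^{\zeta L}(a+t)\eta\|\ge \frac t\kappa\|\eta\|\quad\mbox{for all $\eta\in H$.}$$
Fix $\mu\in\CC$ and take $\zeta=t\mu$, where $0<t\le(1+|\mu|)^{-1}$. We have $\|e^{\zeta L}-{\rm id}-\zeta L\|\le\kappa|\zeta|^2$ and $\|a+t\|\le 2$. With $c=|\mu|\|L\|+2\kappa|\mu|^2$, it follows that
\begin{equation}\label{elow}
\big\|\big(a+t+t\mu L(a)\big)\eta\big\|\ge\Big(\frac t\kappa-ct^2\Big)\|\eta\|.
\end{equation}
The constants here do not depend on $a$.

We now pass to the second dual. Let $p\in C^{**}$ be a projection and write $w=L^{**}(p)$. By Kaplansky's density theorem and the weak$^*$ continuity of $L^{**}$, the pair $(p,w)$ lies in the weak operator closure of the set
$$\{(a,L(a))\,|\,a\in C,\ 0\le a\le 1\}.$$
This set is convex, so $(p,w)$ lies in its strong operator closure as well. Hence \eqref{elow} yields
\begin{equation}\label{elow2}
\|(p+t+t\mu w)\eta\|\ge\Big(\frac t\kappa-ct^2\Big)\|\eta\|\quad\mbox{for all $\eta\in H$.}
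\end{equation}
Let $e=1-p$ and $\xi\in eH$, and take $\eta=\xi-t\mu\, pw\xi$. As $t\to 0$,
$$(p+t+t\mu w)\eta=-t\mu\, pw\xi+t\xi+t\mu\, w\xi+O(t^2)=t(\xi+\mu\, ew\xi)+O(t^2).$$
Dividing \eqref{elow2} by $t$ and letting $t\to0$, we obtain $\|(1+\mu\, ewe)\xi\|\ge\|\xi\|/\kappa$. This holds for all $\xi\in eH$ and $\mu\in\CC$, so $ewe=0$ by Lemma \ref{lop}\,(b). That is,
$$(1-p)L^{**}(p)(1-p)=0$$
for every projection $p\in C^{**}$. Replacing $p$ by $1-p$ gives $pL^{**}(p)p=pL(1)p$.

Define $D(x)=L^{**}(x)-xL(1)$ for $x\in C^{**}$. The last two formulas say that $(1-p)D(p)(1-p)=0$ and $pD(p)p=0$. Consequently,
$$D(p)=D(p)p+pD(p).$$
Applying this to $p$, $p'$, and $p+p'$, where $p$ and $p'$ are orthogonal projections, we get
$$D(p)p'+p'D(p)+D(p')p+pD(p')=0.$$
Therefore $D(h^2)=D(h)h+hD(h)$ for every self-adjoint $h\in C^{**}$ with finite spectrum. By norm density this holds for every self-adjoint $h$, and by polarization for every $h\in C^{**}$. It remains to restrict $D$ to $C$ and apply (F3).
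\end{proof}

A bilinear map $\Delta:C\times C\to C$ is a {\em biderivation} if it is a derivation in each argument. The identity \eqref{ebi} below is due to Bre\v sar, Martindale, and Miers \cite{BMM}.

\begin{lemma}\label{lbi}
Let $\Delta$ be a biderivation of a $C^*$-algebra $C$.
\begin{enumerate}
\item[{\rm (a)}] $\Delta(x,x)=0$ for every $x\in C$.
\item[{\rm (b)}] Suppose that $0$ is the only square-zero element $u$ with $\Delta(u,C)=\{0\}$. Then $\Delta(x,y)=0$ implies $[x,y]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $\Delta(xu,yv)$ in the two possible orders gives $\Delta(x,y)[u,v]=[x,y]\Delta(u,v)$. Substituting $zv$ for $v$, we arrive at
\begin{equation}\label{ebi}
\Delta(x,y)z[u,v]=[x,y]z\Delta(u,v)\quad\mbox{for all $x,y,z,u,v\in C$.}
\end{equation}
Note also that a closed ideal of $C$ is spanned by squares of its elements, and is thus invariant under every derivation.

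(a) Let $\pi$ be an irreducible representation of $C$. If its dimension is at least $2$, then $\pi(C)$ is a noncommutative prime algebra. Since $\Delta(x,x)z[u,v]=0$ by \eqref{ebi}, we get $\pi(\Delta(x,x))=0$. If $\pi$ is one-dimensional, then $C=\CC1+\ker\pi$, so every derivation maps $C$ into $\ker\pi$. Thus $\Delta(x,x)$ vanishes in all irreducible representations.

(b) Suppose $\Delta(x,y)=0$, and let $J$ be the closed ideal generated by $d=[x,y]$. By \eqref{ebi}, $J\Delta(C,C)=\{0\}$. As $\Delta(J,C)\subseteq J$, this gives $\Delta(J,C)=\{0\}$. Hence $J$ contains no nonzero square-zero element. By Kaplansky's criterion \cite[2.12.21]{D}, a $C^*$-algebra with this property (unital or not) is commutative.

For $j,j'\in J$ and $z\in C$ we now have $(jz)j'=j'jz=jj'z$. So the element $[z,j']$ of $J$ is annihilated by $J$, and is therefore $0$. Thus $J$ is central, and $dd^*=[x,yd^*]=0$.
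\end{proof}

\subsection{When is a spectral isometry a Jordan isomorphism?}
We can now prove the first main result. The Mathieu--Schick conjecture is the case where both algebras are $C^*$-algebras.

\begin{theorem}\label{tiso}
Let $A$ and $B$ be semisimple Banach algebras, at least one of which is a $C^*$-algebra. Then every unital surjective spectral isometry $T:A\to B$ is a Jordan isomorphism.
\end{theorem}

\begin{proof}
If $Tx=0$, then $r(y+\lambda x)=r(y)$ for all $y\in A$ and $\lambda\in\CC$. So $1+y+\lambda x$ is invertible whenever $\|y\|<1$, and $x=0$ by Lemma \ref{lsub}\,(b). Thus $T$ is bijective. Replacing $T$ by $T^{-1}$ if necessary, we may assume that $A$ is a $C^*$-algebra. Define
$$x\star y=T^{-1}(Tx\,Ty),\qquad \Delta(x,y)=x\star y-y\star x,\qquad q(x)=x\star x.$$
The product $\star$ is associative and has unity $1$. By (F2), there is a $\gamma\ge1$ such that $\|x\star y\|\le\gamma\|x\|\|y\|$. We must show that $q(x)=x^2$, and we do this in three steps.

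\smallskip
{\em Step 1. For every $x\in A$, the element $q(x)$ commutes with $x$.}

Fix $y\in A$ and let $L=\Delta(y,\,\cdot\,)$. Then
$$T\big(e^{\zeta L}(x)\big)=e^{\zeta Ty}\,Tx\,e^{-\zeta Ty}.$$
By \eqref{ehull}, $T(\Omega(A))=\Omega(B)$, and this set is invariant under conjugation. Hence $\Omega(A)$ is invariant under $e^{\zeta L}$. As $L(1)=0$, Lemma \ref{lkey} shows that $L$ is a derivation of $A$. Since $\Delta$ is skew-symmetric, it is a biderivation.

Suppose $u^2=0$ and $\Delta(u,A)=\{0\}$. Then $Tu$ is central in $B$ and $r(Tu)=r(u)=0$. So $Tu$ lies in the radical of $B$, and $u=0$. Lemma \ref{lbi}\,(b) is thus applicable, and the claim follows from $\Delta(x,q(x))=0$.

\smallskip
{\em Step 2. If $a\in A$ is positive, $\xi\in H$, and $a\xi=0$, then $q(a)\xi=0$.}

We may assume that $\|a\|\le1$. Let $0<t\le1$ and $|\zeta|\le\frac1{12\gamma}$. Let $\mathcal B$ be the closed ball with center $x_0=a+t$ and radius $t/2$. Its elements have norm less than $3$, so $\zeta q$ has Lipschitz constant at most $\frac12$ on $\mathcal B$. Take $y\in A$ with $\|y\|\le t/4$. The map
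$$x\mapsto x_0+y-\zeta\big(q(x)-q(x_0)\big)$$
is a contraction of $\mathcal B$ into itself. Its fixed point $x$ satisfies
$$x+\zeta q(x)=x_0+\zeta q(x_0)+y.$$

We claim that this element is invertible. As $x_0$ is self-adjoint, every point of $\sigma(x)$ is within distance $t/2$ of the interval $[t,t+1]$. Hence $\sigma(x)$ lies in the convex set
$$S=\{\lambda\in\CC\,|\,0<|\lambda|\le3,\ |\arg\lambda|\le\pi/6\}.$$
By \eqref{ehull}, so does $\sigma(Tx)$. For $\lambda\in S$ we have $|\zeta\lambda|\le\frac14$, and so $\lambda(1+\zeta\lambda)$ has positive real part. The spectral mapping theorem gives
$$T(x+\zeta q(x))=Tx+\zeta(Tx)^2\in\Omega(B).$$
Hence $x+\zeta q(x)\in\Omega(A)$, which proves the claim.

By Lemma \ref{lop}\,(a), the operator $x_0+\zeta q(x_0)$ is thus bounded below by $t/4$. Note that $q(x_0)=q(a)+2ta+t^2$. Fix $\mu\in\CC$ and take $\zeta=t\mu$ with $t$ small. For $\xi\in\ker a$ we obtain
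$$\big\|\big(t+t^3\mu+t\mu\, q(a)\big)\xi\big\|\ge\frac t4\|\xi\|.$$
Dividing by $t$ and letting $t\to0$ gives $\|(1+\mu\, q(a))\xi\|\ge\frac14\|\xi\|$. By Step 1, $\ker a$ is invariant under $q(a)$. Lemma \ref{lop}\,(b) now shows that $q(a)$ vanishes on $\ker a$.

\smallskip
{\em Step 3. If $h\in A$ is self-adjoint, then $q(h)=h^2$.}

Set $d=q(h)-h^2$. Suppose that $h\xi=s\xi$ for some $\xi\in H$ and $s\in\mathbb R$. The positive and negative parts $a$ and $b$ of $h-s$ both annihilate $\xi$. Since
$$q(h-s)=q(a-b)=2q(a)+2q(b)-q(a+b),$$
Step 2 gives $q(h-s)\xi=0$. As $d=q(h-s)-(h-s)^2$, it follows that $d\xi=0$.

By Step 1, the $C^*$-algebra generated by $1$, $h$, and $d^*d$ is commutative. Choose a character $\chi$ of this algebra with $\chi(d^*d)=\|d\|^2$, and extend it to a state of $A$. This state is given by a unit vector $\xi\in H$. With $s=\chi(h)$, we have $\|(h-s)\xi\|^2=\chi((h-s)^2)=0$. By the preceding paragraph, $\|d\|^2=\|d\xi\|^2=0$.

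\smallskip
Finally, polarization yields $x\star y+y\star x=xy+yx$ for self-adjoint $x$ and $y$, and hence for all $x,y\in A$.
\end{proof}

The assumption that $T$ is unital is only a normalization.

\begin{corollary}\label{ciso}
Let $T$ be a spectral isometry from a $C^*$-algebra $A$ onto a semisimple Banach algebra $B$. Then there is a central unitary $v\in A$ such that $x\mapsto T(vx)$ is a Jordan isomorphism.
\end{corollary}

\begin{proof}
Choose $v\in A$ with $Tv=1$, so that $r(v)=1$. For $y\in A$, consider the difference of conjugates
$$f(\lambda)=e^{\lambda y}ve^{-\lambda y}-v.$$
We have $r(f(\lambda))=r\big(T(e^{\lambda y}ve^{-\lambda y})-1\big)\le2$. The spectral radius of the entire function $f(\lambda)/\lambda$ thus tends to $0$ at infinity. Its value at $0$ is $r([y,v])$, so $r([y,v])=0$ by Lemma \ref{lsub}\,(a).

If $v$ were not central, there would be an irreducible representation $\pi$ and a vector $\xi$ such that $\xi$ and $\pi(v)\xi$ are linearly independent. Kadison's transitivity theorem would give $y\in A$ with $\pi(y)\xi=0$ and $\pi(yv)\xi=\xi$. Then $\pi([y,v])\xi=\xi$, a contradiction. So $v$ is central, and $\|v\|=1$.

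Let $z=1-|v|$. For $|\lambda|\le 1$ we have $r(1+\lambda Tz)=\|v+\lambda z\|\le1$, which forces $r(Tz)=0$. Hence $z=0$ and $v$ is unitary. Now apply Theorem \ref{tiso} to $x\mapsto T(vx)$.
\end{proof}

\subsection{When does spectral boundedness suffice?}
In this subsection, square-zero elements play the leading role. The following lemma is known. It was derived in \cite{MS2} from a result of Ransford and White \cite{RW}, and we include a proof for completeness.

\begin{lemma}\label{lsq}
Let $T$ be a spectrally bounded linear map from a Banach algebra $A$ onto a semisimple Banach algebra $B$. If $u^2=0$, then $(Tu)^2=0$.
\end{lemma}

\begin{proof}
Let $b=Tu$. We have $r(u+x)^2\le\|(u+x)^2\|\le(2\|u\|+\|x\|)\|x\|$ for all $x\in A$. As $T$ is open, there is a $\gamma\ge1+\|b\|$ such that $r(b+y)^2\le\gamma\|y\|$ for all $y\in B$ with $\|y\|\le1$. In particular, $r(b)=0$, so $F(\lambda)=(1-\lambda b)^{-1}$ is entire.

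Let $|\lambda|\ge1$, and take $v\in B$ with $\|v\|<(2\gamma|\lambda|)^{-1}$. Set $g=1+v(1+\lambda b)$ and $y=g^{-1}v$. Then $\|g-1\|<\frac12$ and $\|y\|<(\gamma|\lambda|)^{-1}$. Hence
$$r(\lambda b+y)^2=|\lambda|^2r(b+y/\lambda)^2\le\gamma|\lambda|\|y\|<1.$$
It follows that
$$g(1-\lambda b-y)F(\lambda)=g-vF(\lambda)=1-\lambda^2vb^2F(\lambda)$$
is invertible. Letting $v$ run through the admissible scalar multiples of an element $z\in B$, we get $r(zb^2F(\lambda))\le2\gamma\|z\|/|\lambda|$. By Lemma \ref{lsub}\,(a), $r(zb^2)=0$. Since $z$ is arbitrary, $b^2=0$.
\end{proof}

As usual, $[A,A]$ stands for the linear span of all commutators in $A$. By Pop's theorem \cite{P}, a $C^*$-algebra $A$ satisfies $A=[A,A]$ if and only if it has no tracial state. The same condition governs \cite[Theorem 2.2]{B}.

\begin{theorem}\label{tbdd}
For a $C^*$-algebra $A\ne\CC$, the following statements are equivalent:
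\begin{enumerate}
\item[{\rm (i)}] $A=[A,A]$.
\item[{\rm (ii)}] Every unital spectrally bounded linear map $T$ from $A$ onto a semisimple Banach algebra $B$ is a Jordan homomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\implies$(ii). Take $\varphi\in B^*$ and set
$$V(x,y)=\varphi\big(Tx\,Ty+Ty\,Tx-T(xy+yx)\big).$$
This is a symmetric bilinear form on $A$, it is bounded by (F2), and $V(1,\,\cdot\,)=0$. We must show that $V=0$. By the noncommutative Grothendieck inequality \cite{H}, there is a positive functional $\omega$ on $A$ such that
$$|V(x,y)|^2\le\omega(x^*x+xx^*)\,\omega(y^*y+yy^*).$$
Hence $V$ extends to a symmetric bilinear form on $M=A^{**}$ that satisfies the same inequality. The extension is jointly continuous in the strong$^*$ topology, and still $V(1,\,\cdot\,)=0$.

Let $u\in M$ have square zero. Then $u=pup'$, where the range projection $p$ and the support projection $p'$ of $u$ are orthogonal. By Kaplansky's density theorem, there are bounded nets $h_i=h_i^*$ and $x_i$ in $A$ converging in the strong$^*$ topology to $p-p'$ and $u$, respectively. The elements $u_i=(h_i)_+x_i(h_i)_-$ of $A$ have square zero and converge to $u$ in the same topology. By Lemma \ref{lsq}, $V(u_i,u_i)=0$. Therefore $V(u,u)=0$.

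We continue as in \cite{MS2}, using the theorem of Pearcy and Topping \cite{PT} that every element of a properly infinite von Neumann algebra is a sum of five square-zero elements. Let $e,e'\in M$ be orthogonal properly infinite projections. If $u\in eMe$ and $u'\in e'Me'$ have square zero, then so does $u+u'$, and hence $V(u,u')=0$. Consequently, $V(e,e')=0$. If $e_1,\dots,e_m$ are properly infinite projections with sum $1$, then also $V(e_j,e_j)=V(1,e_j)=0$. So $V(k,k)=0$ for every linear combination $k$ of $e_1,\dots,e_m$.

Since $A$ has no tracial state, $M$ is properly infinite, and we may identify it with $M\,\overline{\otimes}\,B(\ell^2)$. Let $h\in M$ be self-adjoint. Choose a self-adjoint $h_n\in M_n(M)$ with finite spectrum that is within $1/n$ of the upper-left $n\times n$ corner of $h$. Set $k_n={\rm diag}(h_n,h_n,\dots)$. All nonzero spectral projections of $k_n$ are properly infinite, so $V(k_n,k_n)=0$. The bounded sequence $k_n$ converges strongly to $h$. Thus $V(h,h)=0$, and $V=0$ by polarization.

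(ii)$\implies$(i). If (i) fails, then $A$ has a tracial state $\tau$. Suppose $r(x)<1$, and let $g=\big(\sum_{k\ge0}(x^*)^kx^k\big)^{1/2}$. Then $\|gxg^{-1}\|\le1$, so $|\tau(x)|\le1$. Thus $|\tau(x)|\le r(x)$ for all $x$, and $Tx=2x-\tau(x)1$ is a unital spectrally bounded bijection of $A$. As $A\ne\CC$, there is a self-adjoint $h\ne0$ with $\tau(h)=0$. For this element, $(Th)^2-T(h^2)=2h^2+\tau(h^2)1\ne0$.
\end{proof}

\section{Kaplansky's problem for $C^*$-algebras}\label{s3}

Of the three subsections below, the first concerns arbitrary Banach algebras. The $C^*$-algebras return in the second.

\subsection{A lemma on invariance under multiplication}
Let $\Exp(A)$ be the group of all products $e^{a_1}\cdots e^{a_k}$ with $a_i\in A$. It is the connected component of $1$ in the group of invertible elements. It contains $x-\mu$ whenever $|\mu|>r(x)$, and so it spans $A$. Instead of invertibility preservation, we will only use the weaker condition
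\begin{equation}\label{eexp}
Tw\mbox{ is invertible for every }w\in\Exp(A).
\end{equation}
Under this condition, the conjugations of Section \ref{s2} can be split into left and right multiplications. Liouville type arguments with exponentials, such as the one below, go back to \cite{G,KZ,A1}.

\begin{lemma}\label{lmult}
Let $T$ be a unital linear map from a Banach algebra $A$ onto a semisimple Banach algebra $B$. If $T$ satisfies \eqref{eexp}, then:
\begin{enumerate}
\item[{\rm (a)}] $r(Tx)\le r(x)$ for all $x\in A$, and $T$ is continuous and open.
\item[{\rm (b)}] If $Tx\in\Omega(B)$ and $w\in\Exp(A)$, then $T(xw)$ and $T(wx)$ are invertible.
\item[{\rm (c)}] The kernel of $T$ is a closed ideal, and the induced bijection $A/\ker T\to B$ satisfies \eqref{eexp}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $|\mu|>r(x)$, then $Tx-\mu=T(x-\mu)$ is invertible. Now use (F2).

(b) Write $w=e^{a_1}\cdots e^{a_k}$ and set $w(\lambda)=e^{\lambda a_1}\cdots e^{\lambda a_k}$. By \eqref{eexp},
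$$f(\lambda)=T\big(xw(\lambda)\big)\,T\big(w(\lambda)\big)^{-1}$$
is an entire function. If $|\mu|>r(x)$, then $(x-\mu)w(\lambda)\in\Exp(A)$, and so
$$f(\lambda)-\mu=T\big((x-\mu)w(\lambda)\big)\,T\big(w(\lambda)\big)^{-1}$$
is invertible. Thus $r(f(\lambda))\le r(x)$ for all $\lambda$. By Lemma \ref{lsub}\,(a), $K(f(1))=K(f(0))=K(Tx)$. This set does not contain $0$, so $T(xw)$ is invertible. The proof for $T(wx)$ is the same.

(c) Let $Tx=0$ and $w\in\Exp(A)$. If $Ty\in\Omega(B)$ and $\lambda\in\CC$, then $T(y+\lambda x)\in\Omega(B)$. By (b), $T(yw)+\lambda T(xw)$ is invertible. By (a), the set
$$\{T(yw)\,|\,y\in A,\ Ty\in\Omega(B)\}$$
is open, and it is clearly nonempty. Lemma \ref{lsub}\,(b) gives $T(xw)=0$. Similarly, $T(wx)=0$. As $\Exp(A)$ spans $A$, the kernel is an ideal. The last assertion holds because the quotient map sends $\Exp(A)$ onto $\Exp(A/\ker T)$.
\end{proof}

\subsection{The solution and its corollaries}
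We have everything needed for the second main result.

\begin{theorem}\label{tinv}
Let $A$ be a Banach algebra and $B$ a semisimple Banach algebra, and assume that $A$ or $B$ is a $C^*$-algebra. If a unital surjective linear map $T:A\to B$ preserves invertibility, or merely satisfies \eqref{eexp}, then $T$ is a Jordan homomorphism.
\end{theorem}

\begin{proof}
A quotient of a $C^*$-algebra by a closed ideal is a $C^*$-algebra. By Lemma \ref{lmult}, we may therefore assume that $T$ is bijective, with $T$ and $T^{-1}$ continuous.

\smallskip
{\em Case 1: $B$ is a $C^*$-algebra.} Define a second product on $B$ by $Tx\star Ty=T(xy)$. Fix $b=Ty$ and let $L(a)=a\star b$. Then
$$e^{\zeta L}(Tx)=T(xe^{\zeta y}).$$
By Lemma \ref{lmult}\,(b), this element is invertible whenever $Tx\in\Omega(B)$. Since $L(1)=b$, Lemma \ref{lkey} shows that $a\mapsto a\star b-ab$ is a derivation of $B$.

The same argument, applied to $L(a)=b\star a$, shows that $a\mapsto b\star a-ab$ is a derivation. Adding the inner derivation $a\mapsto[a,b]$, we see that so is $a\mapsto b\star a-ba$. Thus
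$$\Delta(a,b)=a\star b-ab$$
is a biderivation of $B$. By Lemma \ref{lbi}\,(a), $a\star a=a^2$ for all $a\in B$. That is, $T(x^2)=(Tx)^2$ for all $x\in A$.

\smallskip
{\em Case 2: $A$ is a $C^*$-algebra.} By Theorem \ref{tiso}, it suffices to prove that $T$ is a spectral isometry. If it is not, then Lemma \ref{lmult}\,(a) gives an $x\in A$ with $r(Tx)<r(x)$. After multiplying $x$ by a scalar, we may assume that $r(x)=1$ and $1\in\sigma(x)$. Set $z=1-x$. Then $Tz\in\Omega(B)$. On the other hand, $0$ is a boundary point of $\sigma(z)$, and hence an approximate eigenvalue of $z$. Therefore $0\in\sigma(|z|)$.

For $\varepsilon>0$, choose continuous functions $g_1,g_2,g_3:[0,\infty)\to[0,1]$ such that:
\begin{itemize}
\item $g_1=0$ on $[0,2\varepsilon]$ and $g_1=1$ on $[3\varepsilon,\infty)$;
\item $g_2=1$ on $[0,\varepsilon]$ and $g_2=0$ on $[2\varepsilon,\infty)$;
\item $g_3(0)=1$ and $g_3=0$ on $[\varepsilon,\infty)$.
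\end{itemize}
Set $z'=zg_1(|z|)$, $k=g_2(|z|)$, and $f=g_3(|z|)$. Then
$$\|z-z'\|\le3\varepsilon,\qquad z'k=0,\qquad fk=f,\qquad \|f\|=1.$$
Since $\Omega(B)$ is open, we can fix $\varepsilon$ and $\rho>0$ so that $T(z'+y)\in\Omega(B)$ whenever $\|y\|<2\rho$.

Take any $\lambda\in\CC$ and any $y\in A$ with $\|y\|<\rho$. Choose $s\ge0$ with $|\lambda|<\rho(1+s)$, and let $w=1+sk$. Then $w\in\Exp(A)$, $\|w^{-1}\|\le1$, and
$$\Big(z'+yw^{-1}+\frac{\lambda}{1+s}f\Big)w=z'+y+\lambda f.$$
The element in parentheses is mapped by $T$ into $\Omega(B)$. Hence $T(z'+y)+\lambda Tf$ is invertible by Lemma \ref{lmult}\,(b). The elements $T(z'+y)$ with $\|y\|<\rho$ form an open set, so $Tf=0$ by Lemma \ref{lsub}\,(b). This contradicts the injectivity of $T$.
\end{proof}

Applying the theorem to $x\mapsto(T1)^{-1}Tx$, we obtain the Harris--Kadison conjecture in the following form.

\begin{corollary}\label{cHK}
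A surjective linear map $T:A\to B$ between $C^*$-algebras preserves invertibility if and only if there are an invertible $b\in B$ and a unital Jordan homomorphism $J$ from $A$ onto $B$ such that $Tx=b\,Jx$ for all $x\in A$.
\end{corollary}

By Herstein's theorem \cite{Her}, a Jordan homomorphism onto a prime complex algebra is a homomorphism or an antihomomorphism. This gives the next corollary, which covers all simple $C^*$-algebras.

\begin{corollary}\label{cprime}
A unital invertibility preserving linear map from a Banach algebra onto a prime $C^*$-algebra is a homomorphism or an antihomomorphism.
\end{corollary}

There is also a version that does not involve unity.

\begin{corollary}\label{cnon}
Let $A$ and $B$ be Banach algebras, not necessarily unital. Assume that $B$ is semisimple and that $A$ or $B$ is a $C^*$-algebra. If a surjective linear map $T:A\to B$ satisfies $\sigma(Tx)\subseteq\sigma(x)\cup\{0\}$ for all $x\in A$, then $T$ is a Jordan homomorphism.
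\end{corollary}

\begin{proof}
Adjoin a new unity to both algebras. This preserves semisimplicity and, with the appropriate norm, the property of being a $C^*$-algebra. The map $x+\lambda1\mapsto Tx+\lambda1$ is unital and surjective, and it preserves invertibility. Apply Theorem \ref{tinv}.
\end{proof}

The following simple examples show what the hypotheses are needed for. The first one is well known; see \cite{Ru}.

\begin{example}
Define $T:M_2(\CC)\to M_4(\CC)$ by
$$Tx=\left[\begin{matrix}x&x-x^t\cr0&x\end{matrix}\right].$$
This map is unital and preserves the spectrum, but $(Te_{12})^2\ne0$. Surjectivity thus cannot be omitted from Theorems \ref{tiso} and \ref{tinv}.
\end{example}

\begin{example}
Let $B=\CC[X]/(X^2)$. The map $(\alpha,\beta)\mapsto\alpha+(\beta-\alpha)X$ from $\CC^2$ onto $B$ is unital and preserves invertibility, but it sends the idempotent $(0,1)$ to a nonzero nilpotent. So $B$ has to be semisimple in Theorem \ref{tinv}. Further, the functional $(\alpha,\beta)\mapsto\frac12(\alpha+\beta)$ on $\CC^2$ shows that the inequality $r(Tx)\le r(x)$, which holds in the settings of both main theorems, does not suffice by itself.
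\end{example}

\subsection{Concluding remarks}
We have not solved Kaplansky's problem for general semisimple Banach algebras. The proof of Theorem \ref{tinv} does, however, isolate one statement that would be enough. Lemma \ref{lmult} holds in full generality. Lemma \ref{lbi}\,(a) remains true, with the same proof, for continuous biderivations of any semisimple Banach algebra, because continuous derivations leave primitive ideals invariant \cite{Si1}. Thus Case 1 uses the $C^*$-structure of $B$ in an essential way only through Lemma \ref{lkey}.

\begin{question}\label{q}
Let $B$ be a semisimple Banach algebra, and let $L$ be a bounded linear map on $B$ such that $e^{\zeta L}(x)$ is invertible for all $x\in\Omega(B)$ and $\zeta\in\CC$. Must $x\mapsto L(x)-xL(1)$ be a derivation?
\end{question}

A positive answer for a given algebra $B$ would solve Kaplansky's problem for all maps onto $B$, whatever their domain. Our argument uses two features of $C^*$-algebras. One is that the distance from an invertible element $z$ to the noninvertible elements equals $1/\|z^{-1}\|$. The other is the abundance of projections in the second dual. We do not know a substitute for either of them in general.

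\begin{thebibliography}{99}

\bibitem{A1} B.\,Aupetit, Une g\'en\'eralisation du th\'eor\`eme de Gleason--Kahane--\.Zelazko pour les alg\`ebres de Banach, {\em Pacific J. Math.} {\bf 85} (1979), 11--17.

\bibitem{A2} B.\,Aupetit, {\em A Primer on Spectral Theory}, Universitext, Springer, 1991.

\bibitem{A3} B.\,Aupetit, Spectrum-preserving linear mappings between Banach algebras or Jordan--Banach algebras, {\em J. London Math. Soc.} {\bf 62} (2000), 917--924.

\bibitem{B} M.\,Bre\v sar, Commutators and images of noncommutative polynomials, {\em Adv. Math.} {\bf 374} (2020), 107346.

\bibitem{BMM} M.\,Bre\v sar, W.\,S.\,Martindale 3rd, C.\,R.\,Miers, Centralizing maps in prime rings with involution, {\em J. Algebra} {\bf 161} (1993), 342--357.

\bibitem{BS} M.\,Bre\v sar, P.\,\v Semrl, Linear maps preserving the spectral radius, {\em J. Funct. Anal.} {\bf 142} (1996), 360--368.

\bibitem{CHNRR} M.-D.\,Choi, D.\,Hadwin, E.\,Nordgren, H.\,Radjavi, P.\,Rosenthal, On positive linear maps preserving invertibility, {\em J. Funct. Anal.} {\bf 59} (1984), 462--469.

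\bibitem{CH} J.\,Cui, J.\,Hou, Linear maps between Banach algebras compressing certain spectral functions, {\em Rocky Mountain J. Math.} {\bf 34} (2004), 565--584.

\bibitem{D} J.\,Dixmier, {\em $C^*$-Algebras}, North-Holland, 1977.

\bibitem{G} A.\,M.\,Gleason, A characterization of maximal ideals, {\em J. Analyse Math.} {\bf 19} (1967), 171--172.

\bibitem{H} U.\,Haagerup, The Grothendieck inequality for bilinear forms on $C^*$-algebras, {\em Adv. Math.} {\bf 56} (1985), 93--116.

\bibitem{HK} L.\,A.\,Harris, R.\,V.\,Kadison, Affine mappings of invertible operators, {\em Proc. Amer. Math. Soc.} {\bf 124} (1996), 2415--2422.

\bibitem{Her} I.\,N.\,Herstein, Jordan homomorphisms, {\em Trans. Amer. Math. Soc.} {\bf 81} (1956), 331--341.

\bibitem{Kad} R.\,V.\,Kadison, Isometries of operator algebras, {\em Ann. Math.} {\bf 54} (1951), 325--338.

\bibitem{KZ} J.-P.\,Kahane, W.\,\.Zelazko, A characterization of maximal ideals in commutative Banach algebras, {\em Studia Math.} {\bf 29} (1968), 339--343.

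\bibitem{Kap} I.\,Kaplansky, {\em Algebraic and Analytic Aspects of Operator Algebras}, CBMS Regional Conference Series in Mathematics {\bf 1}, Amer. Math. Soc., 1970.

\bibitem{LM} Y.-F.\,Lin, M.\,Mathieu, Jordan isomorphism of purely infinite $C^*$-algebras, {\em Quart. J. Math.} {\bf 58} (2007), 249--253.

\bibitem{MS1} M.\,Mathieu, G.\,J.\,Schick, First results on spectrally bounded operators, {\em Studia Math.} {\bf 152} (2002), 187--199.

\bibitem{MS2} M.\,Mathieu, G.\,J.\,Schick, Spectrally bounded operators from von Neumann algebras, {\em J. Operator Theory} {\bf 49} (2003), 285--293.

\bibitem{MSz} M.\,Mathieu, F.\,Schulz, Invertibility preserving mappings onto finite $C^*$-algebras, {\em Studia Math.} {\bf 272} (2023).

\bibitem{MSo} M.\,Mathieu, A.\,R.\,Sourour, Spectral isometries on non-simple $C^*$-algebras, {\em Proc. Amer. Math. Soc.} {\bf 142} (2014), 129--135.

\bibitem{N} M.\,Nagasawa, Isomorphisms between commutative Banach algebras with an application to rings of analytic functions, {\em K\=odai Math. Sem. Rep.} {\bf 11} (1959), 182--188.

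\bibitem{PT} C.\,Pearcy, D.\,Topping, Sums of small numbers of idempotents, {\em Michigan Math. J.} {\bf 14} (1967), 453--465.

\bibitem{P} C.\,Pop, Finite sums of commutators, {\em Proc. Amer. Math. Soc.} {\bf 130} (2002), 3039--3041.

\bibitem{RW} T.\,Ransford, M.\,White, Spectral characterization of algebraic elements, {\em Bull. London Math. Soc.} {\bf 33} (2001), 77--82.

\bibitem{Ru} B.\,Russo, Linear mappings of operator algebras, {\em Proc. Amer. Math. Soc.} {\bf 17} (1966), 1019--1022.

\bibitem{Se} P.\,\v Semrl, Spectrally bounded linear maps on $B(H)$, {\em Quart. J. Math.} {\bf 49} (1998), 87--92.

\bibitem{Si1} A.\,M.\,Sinclair, Continuous derivations on Banach algebras, {\em Proc. Amer. Math. Soc.} {\bf 20} (1969), 166--170.

\bibitem{Si2} A.\,M.\,Sinclair, Jordan homomorphisms and derivations on semisimple Banach algebras, {\em Proc. Amer. Math. Soc.} {\bf 24} (1970), 209--214.

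\bibitem{So} A.\,R.\,Sourour, Invertibility preserving linear maps on $\mathcal L(X)$, {\em Trans. Amer. Math. Soc.} {\bf 348} (1996), 13--30.

\end{thebibliography}
\end{document}
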